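\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{\sc Theorem}
\newtheorem{prop}{\sc Proposition}
\theoremstyle{definition}
\newtheorem{defi}{\sc Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Absolutely continuous spectrum and analytic mixing]{Absolutely continuous spectrum for a class of analytic mixing Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
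We construct a non-constant real-analytic potential above a real-analytic mixing flow of the three-torus, such that the Schr\"odinger operator along every orbit has no eigenvalues and has purely absolutely continuous spectrum on $(0,\infty)$. We obtain an analogous example of Jacobi matrices with an interval of purely absolutely continuous spectrum above an analytic mixing diffeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

A flow $\Phi^t$ on a compact manifold $X$, a function $V:X\to\R$ and a point $x\in X$ determine a Schr\"odinger operator on $L^2(\R)$,
\begin{equation}\label{H}\tag{$*$}
(H_xu)(t)=-u''(t)+V(\Phi^tx)\,u(t).
\end{equation}
In discrete time, a diffeomorphism $T$ and a function $a:X\to(0,\infty)$ determine a Jacobi matrix on $\ell^2(\Z)$,
\begin{equation}\label{J}\tag{$**$}
(J_xu)_n=a(T^nx)\,u_{n+1}+a(T^{n-1}x)\,u_{n-1}.
\end{equation}

For such operators, absolutely continuous spectrum is a sign of order. By Kotani's theorem \cite{K}, it can only occur if the past of the potential determines its future. We show that this order is compatible with mixing, even when all the data are analytic. In informal terms, our result reads as follows.

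\medskip
\noindent{\bf Theorem.} {\it Some real-analytic, volume preserving, mixing systems carry non-constant real-analytic sampling functions whose operators have, at every base point, an interval of purely absolutely continuous spectrum.}
\medskip

The Kotani--Last conjecture predicted that an ergodic operator with absolutely continuous spectrum has almost periodic coefficients. It was disproved by Avila \cite{A} and, for Jacobi matrices, by Volberg and Yuditskii \cite{VY}. Damanik and Yuditskii \cite{DY} adapted the second construction to the continuum. The systems of \cite{VY,DY} are extensions of translations on compact groups.

In the introduction of \cite{A}, Avila raises the question whether some natural condition on the dynamics, stronger than the lack of almost periodicity, prevents absolutely continuous spectrum. Answering Jitomirskaya, he shows that weak mixing is not such a condition. His examples have continuous sampling functions, and in the continuum they live on solenoids. You and Zhou \cite{YZ} later obtained a simpler weakly mixing example by reducibility.

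Mixing is the next condition to test, and it is not established for any of these examples. The classical results on smooth mixing systems point the other way: hyperbolic toral automorphisms lead to positive Lyapunov exponents and localization at small coupling \cite{CS,BS}. We will see that mixing does not prevent absolutely continuous spectrum, and that adding analyticity of the dynamics and of the sampling function does not change the answer. We know of no earlier example with analytic mixing dynamics.

Our potential is an infinite train of solitons, with one soliton placed at each passage of the orbit through a cross-section. The train is corrected so as to be exactly reflectionless. Infinite collections of solitons go back to Zakharov \cite{Z}; see \cite{GKZ,Do} for constructions as limits of multisolitons. The algebra that we use to compute their spectrum is classical in substance: it consists of Marchenko's representation of reflectionless potentials \cite{M,HMR} and of the Darboux transformation \cite{De}. The new ingredient is Proposition \ref{train}, which builds the train as a holomorphic function of the whole sequence of its spacings. The mixing flow is that of Fayad \cite{F}.

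\medskip

To state the result precisely, we name the property that will be proved.

\begin{defi}
The operator \eqref{H} or \eqref{J} is \emph{transparent} on an open interval $I$ if, for every $E\in I$, all solutions of its eigenvalue equation at energy $E$ are bounded.
\end{defi}

\begin{theo}\label{main}
There is a real-analytic reparametrization $\Phi^t$ of a minimal linear flow on $\T^3$, mixing for its invariant volume, with the following properties.
\begin{enumerate}
\item[(i)] There is a real-analytic $V:\T^3\to\R$, non-constant along every orbit, such that for every $x\in\T^3$ the operator $H_x$ is transparent on $(0,\infty)$ and has no eigenvalues.
\item[(ii)] For every sufficiently small $\tau>0$, there is a real-analytic $a:\T^3\to(0,\infty)$, non-constant along every orbit of the mixing diffeomorphism $T=\Phi^\tau$, such that for every $x\in\T^3$ the matrix $J_x$ is transparent on $(-2,2)$.
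\end{enumerate}
In particular $(0,\infty)$, respectively $(-2,2)$, is contained in the spectrum, and the spectrum is purely absolutely continuous there.
\end{theo}

\begin{rem}
Transparency needs no arithmetic condition. We obtain it above every special flow with analytic ceiling function over any toral translation (Theorem \ref{special}).
\end{rem}

\begin{rem}
We do not claim absolute continuity outside the two intervals. Also, (ii) concerns Jacobi matrices: our method does not give an analytic mixing example of the form $u_{n+1}+u_{n-1}+V(T^nx)u_n$.
\end{rem}

The difficulty with analyticity is that a mixing flow stretches small intervals, so that the functions $V\circ\Phi^t$ cannot be bounded on a common complex neighborhood of the torus. In our example, however, the stretching comes entirely from the accumulation of return times, while the return map is a translation and preserves complex strips. Thus, for a complex base point, the positions of the solitons may drift far from the real axis, but all their spacings stay in a fixed sector. We solve the equations of the train along the broken line that joins these complex positions, and only the spacings enter the estimates.

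\section{Soliton trains and absolutely continuous spectrum}\label{sec2}

The last assertion of Theorem \ref{main} is a consequence of the following result from subordinacy theory; see \cite{GP,Gi,S} and \cite[Section 3.3]{T}.

\medskip
\noindent{\bf The bounded solutions criterion.} Consider a Schr\"odinger operator on the line with bounded potential, or a Jacobi matrix on $\Z$ with bounded coefficients whose off-diagonal entries are bounded away from zero. If it is transparent on $I$, then $I$ is contained in its spectrum, and the spectrum is purely absolutely continuous on $I$.
\medskip

We will get transparency from a differential equation for a pair $(\varphi,M)$, where $\varphi\in\ell^2(\Z,\R)$ and $M$ is a bounded symmetric operator on this space. We write $|\varphi|$ for the norm and $\top$ for transposition, without complex conjugation. For $\eps\ge0$, put
\[
B=M^2+\varphi\varphi^\top,\qquad g=\sum_{n\ge0}\frac{(\eps B)^n}{2n+1}.
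\]
On the open set where $\eps\|B\|<1$, consider the analytic system
\begin{equation}\label{sys}
\varphi'=-Mg\varphi,\qquad M'=Bg-MgM.
\end{equation}
Since $g$ is symmetric and commutes with $B$,
\[
M'M+MM'=(B-M^2)gM+Mg(B-M^2)=-(\varphi\varphi^\top)'.
\]
Hence $B$ and $g$ are constant along solutions.

For $\eps=0$ the system is $\varphi'=-M\varphi$, $M'=\varphi\varphi^\top$. Its scalar version is solved by $\varphi=1/\cosh t$, $M=\tanh t$, and then $-2\varphi^2$ is the one-soliton potential.

For $z$ outside the spectrum of $M$, define
\begin{equation}\label{m}
m(z)=z+F(z),\qquad F(z)=\varphi^\top(M-z)^{-1}\varphi .
\end{equation}
This is the form taken by the Weyl function in Marchenko's representation \cite{M,HMR}. By the spectral theorem,
\begin{equation}\label{herg}
\Im m(i\nu)\ge\nu\qquad\text{for all }\nu>0.
\end{equation}

\begin{prop}\label{cont}
If $(\varphi,M)$ is a bounded solution of \eqref{sys} on $\R$ with $\eps=0$, then $-d^2/dt^2-2|\varphi(t)|^2$ is transparent on $(0,\infty)$.
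\end{prop}

\begin{proof}
Let $z=i\nu$ with $\nu>0$. Differentiating in $t$ gives
\[
F'=-2\varphi^\top M(M-z)^{-1}\varphi-F^2=-2|\varphi|^2-2zF-F^2,
\]
that is, $m'+m^2=z^2-2|\varphi|^2$. So $u(t)=\exp\int_0^tm$ solves the eigenvalue equation at energy $\nu^2$. The Wronskian $\Im(u'\bar u)=|u|^2\Im m$ is constant and positive. Therefore $u$ and $\bar u$ are independent, and they are bounded by \eqref{herg}.
\end{proof}

For $\eps=\beta^{-2}>0$, the system is chosen so that its flow at time $1/\beta$ is a Darboux transformation. Assume that $\eps\|B\|\le1/4$. Then $\|M\|\le\beta/2$ and $|\varphi|\le\beta/2$, so that $b=-m(-\beta)$ lies in $[\beta/2,\beta]$. Along a solution we set
\begin{equation}\label{a}
c(t)=\frac{b(t-1/\beta)+b(t)}{2\beta},\qquad a(t)=\big(c(t)\,c(t+1/\beta)\big)^{-1/2}.
\end{equation}

\begin{prop}\label{disc}
Let $(\varphi,M)$ be a solution of \eqref{sys} on $\R$, with $\eps=\beta^{-2}$ and $\eps\|B\|\le1/4$. Then the Jacobi matrix with zero diagonal and off-diagonal entries $a_n=a(n/\beta)$ is transparent on $(-2,2)$.
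\end{prop}

\begin{proof}
We first compute the flow at time $1/\beta$. Let $Y,Z$ solve
\[
Y'=gZ,\qquad Z'=gBY,\qquad Y(0)=I,\quad Z(0)=M(0).
\]
Then $(Z-MY)'=-Mg(Z-MY)$, so $Z=MY$ at all times.

From now on $\varphi,M$ denote the values at time $0$. Since $g\sqrt B/\beta=\operatorname{artanh}(\sqrt B/\beta)$, solving the linear system gives
\[
Y(1/\beta)=\Gamma(I+M/\beta),\qquad Z(1/\beta)=\Gamma(B/\beta+M),
\]
where $\Gamma=(I-\eps B)^{-1/2}$. Hence $M(1/\beta)=\Gamma\tilde M\Gamma^{-1}$, with
\[
\tilde M=(B+\beta M)(\beta+M)^{-1}=M+\varphi\psi^\top,\qquad \psi=(\beta+M)^{-1}\varphi .
\]
Using $M\psi=\varphi-\beta\psi$, one finds $B-\tilde M^2=(\beta-\tilde M)\varphi\psi^\top$.

Let $z=i\nu$ with $\nu>0$. We have $F(z)=\operatorname{tr}\big((B-M^2)(M-z)^{-1}\big)$, and $\Gamma$ commutes with $B$. So the value of $F(z)$ at time $1/\beta$ is
\[
\psi^\top(\tilde M-z)^{-1}(\beta-\tilde M)\varphi=-F(-\beta)+(\beta-z)\frac h{1+h},
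\]
where, by the resolvent identity,
\[
h=\psi^\top(M-z)^{-1}\varphi=\frac{F(z)-F(-\beta)}{\beta+z},\qquad 1+h=\frac{m(z)+b}{\beta+z}.
\]
The same computation applies at every time. Denote by $m_n,b_n,c_n$ the values of $m(z),b,c$ at time $n/\beta$, and put $\lambda=\sqrt{\beta^2+\nu^2}$. We have obtained
\[
m_{n+1}=b_n-\frac{\lambda^2}{m_n+b_n}.
\]

Let $\omega_n=(m_n+b_n)/\lambda$ and $E=2\beta/\lambda$. Then $\omega_{n+1}=Ec_{n+1}-1/\omega_n$. The sequence defined by $u_0=1$ and $u_{n+1}=\omega_nu_n$ therefore solves
\begin{equation}\label{string}
u_{n+1}+u_{n-1}=Ec_nu_n.
\end{equation}
The Wronskian $\Im(u_{n+1}\bar u_n)=|u_n|^2\Im\omega_n$ is constant and positive. By \eqref{herg}, $u$ and $\bar u$ are independent bounded solutions.

As $\nu$ varies, $E$ covers $(0,2)$. Multiplication by $(-1)^n$ takes care of $E\in(-2,0)$, and for $E=0$ all solutions of \eqref{string} are periodic. Finally, the substitution $v_n=\sqrt{c_n}\,u_n$ turns \eqref{string} into $a_nv_{n+1}+a_{n-1}v_{n-1}=Ev_n$.
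\end{proof}

What is needed next is a family of bounded solutions of \eqref{sys}, parametrized analytically by the phase space of a mixing flow.

\section{Transparent potentials above mixing flows}

\subsection{Special flows}
Let $\alpha\in\R^d$ and let $r:\T^d\to(0,\infty)$ be real-analytic. The special flow over $y\mapsto y+\alpha$ with ceiling function $r$ is the flow $\Phi^t(y,s)=(y,s+t)$ on
\[
X=(\T^d\times\R)\big/\big((y,s+r(y))\sim(y+\alpha,s)\big).
\]
The space $X$ is a compact analytic manifold, and the flow is analytic and preserves the volume $dy\,ds$. We identify functions on $X$ with their lifts to $\T^d\times\R$. We write $S_jr$, $j\in\Z$, for the Birkhoff sums of $r$, so that $(y,s+S_jr(y))\sim(y+j\alpha,s)$.

The general form of our construction is the following.

\begin{theo}\label{special}
Let $\Phi^t$ be any such special flow.
\begin{enumerate}
\item[(i)] There is a real-analytic $V:X\to\R$, non-constant along every orbit, such that every $H_x$ is transparent on $(0,\infty)$.
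\item[(ii)] For every sufficiently small $\tau>0$, there is a real-analytic $a:X\to(0,\infty)$, non-constant along every orbit of $T=\Phi^\tau$, such that every $J_x$ is transparent on $(-2,2)$.
\end{enumerate}
\end{theo}

The next two subsections deduce Theorem \ref{main} from this statement.

\subsection{Choice of the flow}\label{choice}
Let $\alpha=(\alpha_1,\alpha_2)$, and let $q_n$ and $q'_n$ be the denominators of the convergents of $\alpha_1$ and $\alpha_2$. The following result concerns a class of vectors introduced by Yoccoz \cite{Y}.

\medskip
\noindent{\bf Fayad's theorem} \cite{F}. {\it If $q'_n\ge e^{3q_n}$ and $q_{n+1}\ge e^{3q'_n}$ for all $n\ge1$, then there is a real-analytic $r>0$ on $\T^2$ such that the special flow is mixing. This flow is an analytic reparametrization of the minimal linear flow of vector $(\alpha_1,\alpha_2,1)$ on $\T^3$.}
\medskip

By choosing the partial quotients of $\alpha_1$ and $\alpha_2$ in turn, we can impose the stronger conditions used in \cite{FQ}:
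\begin{equation}\label{freq}
q_1\ge2,\qquad q'_n\ge e^{q_n^5},\qquad q_{n+1}\ge e^{(q'_n)^5}\qquad(n\ge1).
\end{equation}
The flow of Theorem \ref{main} is the mixing flow associated with such a vector. Its time-$\tau$ maps are mixing for all $\tau>0$.

\subsection{Absence of eigenvalues}
Gordon's theorem \cite{Go}, in the version of \cite[Theorem 1]{DS}, has the following consequence. Let $W$ be bounded, and suppose that for some sequence $\ell_n\to\infty$ and every $C>0$,
\begin{equation}\label{gordon}
e^{C\ell_n}\sup_{|t|\le\ell_n}|W(t+\ell_n)-W(t)|\longrightarrow0.
\end{equation}
Then $-d^2/dt^2+W$ has no eigenvalues. (The periodic approximants are the periodic extensions of $W|_{[0,\ell_n)}$.)

We verify \eqref{gordon} with the recurrence times $q_nq'_n$ of the translation, which Fayad and Qu \cite{FQ} used for the same purpose in discrete time.

\begin{prop}\label{noev}
If $\alpha$ satisfies \eqref{freq} and $V\in C^1(X,\R)$, then no $H_x$ has an eigenvalue.
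\end{prop}

\begin{proof}
Moving $x$ along its orbit translates the potential, so we may assume that $x=(y,0)$.

Given $(y,t)$, choose $j$ with $|j|\le C(1+|t|)$ such that $t-S_jr(y)\in[0,\max r]$. Differentiating the identity $V(y,t)=V(y+j\alpha,t-S_jr(y))$ gives $|\nabla_yV(y,t)|\le C(1+|t|)$.

Let $j_n=q_nq'_n$. By \eqref{freq}, both coordinates of $j_n\alpha$ are within $q'_n/q_{n+1}\le e^{-j_n^2}$ of an integer. The number $\ell_n=S_{j_n}r(y)$ is comparable to $j_n$, and for $|t|\le\ell_n$,
\[
|V(y,t+\ell_n)-V(y,t)|=|V(y+j_n\alpha,t)-V(y,t)|\le Cj_ne^{-j_n^2}.
\]
This gives \eqref{gordon}.
\end{proof}

Theorem \ref{main} is thus reduced to Theorem \ref{special}.

\subsection{Choice of the sampling functions}
Let $\cE$ be the complex Banach space of pairs $\xi=(\varphi,M)$, where $\varphi\in\ell^2(\Z,\C)$ and $M=M^\top$ is a bounded operator. Let $U$ be the shift of indices on $\cE$, which replaces $\varphi_k$ by $\varphi_{k+1}$ and $M_{kj}$ by $M_{k+1,j+1}$. For $\Lambda>2$, put
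\[
\cD=\{\zeta\in\C:\ \Re\zeta>1,\ |\Im\zeta|<\Re\zeta,\ |\zeta|<\Lambda\}.
\]
On sequences $\rho\in\cD^\Z$ we write $(\sigma\rho)_j=\rho_{j+1}$. The next proposition provides a train of solitons with spacings $L\rho_j$.

\begin{prop}\label{train}
Given $\Lambda$, there are $L,\eps_0,C>0$ such that for every $\eps\in[0,\eps_0]$ there is a map $\xi:\cD^\Z\to\cE$ with the following properties.
\begin{enumerate}
\item $\|\xi(\rho)\|\le C$. If each $\rho_j$ depends holomorphically on a parameter in an open subset of $\C^d$, then so does $\xi(\rho)$.
\item If $\rho$ is real, then $\xi(\rho)$ is real. The solution $\xi(\rho,t)=(\varphi(\rho,t),M(\rho,t))$ of \eqref{sys} starting at $\xi(\rho)$ is defined for all $t\in\R$, and it satisfies $\|\xi(\rho,t)\|\le C$ and $\eps\|B\|\le1/4$.
\item If $\rho$ is real, then $\xi(\sigma\rho,t)=U\xi(\rho,t+L\rho_0)$.
\item If $\rho$ is real, then $|\varphi(\rho,0)|\ge1$ and $|\varphi(\rho,L\rho_0/2)|\le1/2$.
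\end{enumerate}
\end{prop}

We postpone its proof to Section \ref{proof}.

\begin{proof}[Proof of Theorem \ref{special}]
Take $\Lambda=3\max r/\min r$ and set
\[
\rho_j(y)=\frac{2\,r(y+j\alpha)}{\min r},\qquad \kappa=\frac{2L}{\min r}.
\]
The function $2r/\min r$ maps a thin complex strip around $\T^d$ into $\cD$. This strip is invariant under translation by $\alpha$, so all the $\rho_j$ are holomorphic on it with values in $\cD$. By (1), the map $y\mapsto\xi(\rho(y))$ is real-analytic.

The flow of an analytic vector field on a Banach space is analytic in the time and the initial condition. Hence, by (2),
\[
\Xi(y,t)=\xi(\rho(y),\kappa t)
\]
is real-analytic and bounded on $\T^d\times\R$. Since $\rho(y+\alpha)=\sigma\rho(y)$ and $L\rho_0(y)=\kappa r(y)$, property (3) reads
\[
\Xi(y+\alpha,t)=U\,\Xi(y,t+r(y)).
\]
The quantities $|\varphi|^2$ and $m(z)$ are invariant under $U$. Evaluated at $\Xi$, they therefore define real-analytic functions on $X$. By (4), $|\varphi|^2$ takes a value $\ge1$ and a value $\le1/4$ on every orbit of the flow.

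For (i), take $\eps=0$ and $V=-2\kappa^2|\varphi|^2$. After the change of variable $t\mapsto\kappa t$, the operator $\kappa^{-2}H_x$ is that of Proposition \ref{cont}.

For (ii), take $\beta=1/(\kappa\tau)$ and $\eps=\beta^{-2}$, with $\tau$ so small that $\eps\le\eps_0$. Formula \eqref{a} becomes
\[
c=\frac{b\circ T^{-1}+b}{2\beta},\qquad a=(c\cdot c\circ T)^{-1/2}.
\]
It defines a positive analytic function $a$ on $X$, and every $J_x$ is transparent on $(-2,2)$ by Proposition \ref{disc}.

It remains to see that $a$ is non-constant along the orbits of $T$. The bounds in (2) do not depend on $\beta$. Hence $|\varphi|^2$ varies by $O(\beta^{-1})$ during a time $\tau$ of the flow, and $b=\beta-|\varphi|^2/\beta+O(\beta^{-2})$. It follows that
\[
\beta^2(a-1)=|\varphi|^2+O(\beta^{-1})
\]
uniformly on $X$. For small $\tau$, the left side thus takes a value $\ge3/4$ and a value $\le1/2$ on every orbit of $T$.
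\end{proof}

\subsection{Proof of Proposition \ref{train}}\label{proof}
In this subsection, $C$ and $C_0$ denote constants that depend only on $\Lambda$. In particular they do not depend on $L\ge1$, on $\rho$, or on $\eps$.

\medskip
\noindent{\sl The approximate train.}
Let $s_k=kL$, let $\rho(s)=\rho_k$ for $s_k\le s<s_{k+1}$, and let $t(s)=\int_0^s\rho$. We will solve \eqref{sys} along the broken line $t(s)$, which means that we look for continuous $\varphi(s),M(s)$ with
\begin{equation}\label{syss}
\frac{d\varphi}{ds}=-\rho\,Mg\varphi,\qquad \frac{dM}{ds}=\rho\,(Bg-MgM).
\end{equation}
These equations are understood entry by entry, in integrated form.

Define a vector $p(s)$ and a diagonal matrix $D(s)$ by
\[
p_k(s)=\frac1{\cosh(t(s)-t(s_k))},\qquad D_{kk}(s)=\tanh(t(s)-t(s_k)).
\]
Then $dp/ds=-\rho Dp$. The number $\zeta=t(s)-t(s_k)$ satisfies $|\Im\zeta|\le|\Re\zeta|$. On this double sector,
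\[
|\cosh\zeta|^2=\sinh^2(\Re\zeta)+\cos^2(\Im\zeta)
\]
is comparable to $e^{2|\Re\zeta|}$. Since $\Re\rho>1$, we get, for $u$ between $s_k$ and $s$,
\begin{equation}\label{p}
|p_k(s)|\le Ce^{-|s-s_k|},\qquad |p_k(s)/p_k(u)|\le Ce^{-|s-u|}.
\end{equation}

\medskip
\noindent{\sl Function spaces.}
Let $w(s)=(1+|s|)^{-2}$. For all real $s,s',u$ we have $w(s-u)w(u-s')\le w(s-s')$ and
\begin{equation}\label{conv}
\int_\R w(s-u)w(u-s')\,du+\sum_{l\in\Z}w(s-s_l)w(s_l-s')\le Cw(s-s').
\end{equation}
We use a Banach space $\cX$ of vectors and two Banach spaces $\cA$, $\cQ$ of matrices. Their entries are continuous complex functions of $s\in\R$, and their norms are
\begin{gather*}
\|f\|_\cX=\sup_{k,s}\frac{|f_k(s)|}{w(s-s_k)},\qquad
\|M\|_\cA=\sup_{k,j,s}\frac{|M_{kj}(s)|}{w(s_k-s_j)},\\
\|Q\|_\cQ=\sup_{k,j,s}\frac{|Q_{kj}(s)|}{w(s-s_k)w(s-s_j)}.
\end{gather*}
We have $\|p\|_\cX\le C$ and $\|Q\|_\cA\le\|Q\|_\cQ$. By \eqref{conv}, the products
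\[
\cA\times\cA\to\cA,\qquad \cA\times\cX\to\cX,\qquad \cA\times\cQ\to\cQ,\qquad \cQ\times\cA\to\cQ
\]
have norm at most $C$, and so does the map $(f,\tilde f)\mapsto f\tilde f^\top$ from $\cX\times\cX$ to $\cQ$. By the Schur test,
\begin{equation}\label{schur}
\|(\varphi(s),M(s))\|_\cE\le C(\|\varphi\|_\cX+\|M\|_\cA)\qquad\text{for all }s.
\end{equation}

Let $s_{kj}=(s_k+s_j)/2$, and define
\[
(\cI Q)_{kj}(s)=\int_{s_{kj}}^s\rho\,Q_{kj}\,du,\qquad
(\cS f)_k(s)=\int_{s_k}^s\frac{p_k(s)}{p_k(u)}\,\rho(u)f_k(u)\,du.
\]
By \eqref{p} and \eqref{conv}, the operators $\cI:\cQ\to\cA$ and $\cS:\cX\to\cX$ have norm at most $C$. The operator $\cI$ preserves symmetry.

The diagonal part of $\cI(pp^\top)$ is $D$. Its off-diagonal part $R$ satisfies $|R_{kj}|\le C(1+|s_k-s_j|)e^{-|s_k-s_j|}$, so that
\begin{equation}\label{R}
\|R\|_\cA\le Ce^{-L/2}.
\end{equation}

We separate the terms that depend on $\eps$ by writing
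\[
Mg\varphi=M\varphi+\eps G_1,\qquad Bg-MgM=\varphi\varphi^\top+\eps G_2,
\]
where
\[
G_1=\sum_{n\ge1}\frac{\eps^{n-1}MB^n\varphi}{2n+1},\qquad
G_2=\sum_{n\ge1}\frac{\eps^{n-1}(B^{n+1}-MB^nM)}{2n+1}.
\]
Expand $B^{n+1}-MB^nM$ using $B=M^2+\varphi\varphi^\top$. The two terms $M^{2n+2}$ cancel, and each of the fewer than $2^{n+2}$ remaining products contains a factor $\varphi\varphi^\top\in\cQ$. Hence, on any ball of $\cX\times\cA$ and for small enough $\eps$, the maps $G_1$ and $G_2$ are bounded and Lipschitz with values in $\cX$ and $\cQ$ respectively. The bounds and the smallness of $\eps$ depend only on the radius of the ball. Also, $G_2$ is symmetric when $M$ is.

\medskip
\noindent{\sl The integral equations.}
We look for a solution of the form
\[
\varphi=p+f,\qquad M=\cI(\varphi\varphi^\top)+N,
\]
with $f\in\cX$, $N=N^\top\in\cA$ and $\|f\|+\|N\|\le1$. For such pairs, $\|\varphi\|_\cX+\|M\|_\cA\le C$. It suffices to solve
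\begin{equation}\label{int}
f=-\cS\big((M-D)\varphi+\eps G_1\big),\qquad N=\eps\,\cI G_2 .
\end{equation}
Indeed, $d(\cS f)/ds=-\rho D\,\cS f+\rho f$ for any $f\in\cX$, so \eqref{int} implies \eqref{syss}. It also implies $\varphi_k(s_k)=1$ for all $k$.

With $A(f)=\cI(fp^\top+pf^\top)$, we have
\begin{equation}\label{expand}
(M-D)\varphi=A(f)p+R\varphi+A(f)f+\cI(ff^\top)\varphi+N\varphi .
\end{equation}
The linear term $A(f)p$ is not small. We will show that, up to a small error, it is of Volterra type.

\medskip
\noindent{\sl The linear term.}
For $j\ne k$, let $\chi_{kj}$ be the indicator function of the half-line $\{u:|u-s_j|\le|u-s_k|\}$, whose endpoint is $s_{kj}$. Then $A(f)p=Pf+\tilde Pf$, where
\begin{align*}
(Pf)_k(u)&=2p_k(u)\int_{s_k}^u\rho\,p_kf_k+\sum_{j\ne k}\chi_{kj}(u)\,p_j(u)\int_{s_{kj}}^u\rho\,p_jf_k,\\
(\tilde Pf)_k(u)&=\sum_{j\ne k}p_j(u)\left(\int_{s_{kj}}^u\rho\,p_kf_j+(1-\chi_{kj}(u))\int_{s_{kj}}^u\rho\,p_jf_k\right).
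\end{align*}

Consider the term of index $j$ in $(\tilde Pf)_k(u)$, and let $\delta=|s_k-s_j|\ge L$. If $\chi_{kj}(u)=1$, only the first integral is present. It runs over points at distance at least $\delta/2$ from $s_k$, so it is at most $Ce^{-\delta/2}\|f\|$. If $\chi_{kj}(u)=0$, both integrals are at most $C\|f\|$, and $|u-s_j|\ge\delta/2$. In either case the term is bounded by
\[
Ce^{-\delta/4}e^{-|u-s_j|/2}\|f\|\le Ce^{-L/8}\,w(s_k-s_j)\,w(u-s_j)\,\|f\|.
\]
Summing over $j$ with \eqref{conv} gives
\begin{equation}\label{Ptilde}
\|\tilde P\|\le Ce^{-L/8}.
\end{equation}
In particular $P$ is bounded on $\cX$.

Let $K=\cS P$, and denote by $[u,s]$ the segment between $u$ and $s$, in either order. Every interval of integration in $(Pf)_k(u)$ is contained in $[s_k,u]$. So, by \eqref{p},
\[
|(Kf)_k(s)|\le C\sum_j\int_{[s_k,s]}\int_{[s_k,u]}e^{-|s-u|-|u-s_j|-|v-s_j|}\,|f_k(v)|\,dv\,du .
\]
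By the triangle inequality, the exponential is at most
\[
e^{-|s-v|/2}\,e^{-|u-s_j|/2}\,e^{-|v-s_j|/2}.
\]
Put $\gamma(v)=\sum_je^{-|v-s_j|/2}$. Integrating in $u$, we get
\[
|(Kf)_k(s)|\le C_0\int_{[s_k,s]}e^{-|s-v|/2}\,\gamma(v)\,|f_k(v)|\,dv .
\]
Iterating this inequality gives, for $n\ge1$,
\[
|(K^nf)_k(s)|\le C_0\int_{[s_k,s]}e^{-|s-v|/2}\,\gamma(v)\,\frac{\big(C_0\int_{[v,s]}\gamma\big)^{n-1}}{(n-1)!}\,|f_k(v)|\,dv .
\]

The function $\gamma$ is bounded by $C$, is $L$-periodic, and has integral $4$ over a period. Thus $\int_{[v,s]}\gamma\le4+4|s-v|/L$. We also have $\theta^{n-1}/(n-1)!\le2^{1-n}e^{2\theta}$ for $\theta\ge0$. Hence, for $L\ge32C_0$, the last kernel is at most $C2^{-n}e^{-|s-v|/4}$. By \eqref{conv}, $\|K^n\|\le C2^{-n}$, and therefore
\begin{equation}\label{inv}
\|(I+K)^{-1}\|\le C.
\end{equation}

\medskip
\noindent{\sl The fixed point.}
By \eqref{expand}, the system \eqref{int} is equivalent to the statement that $(f,N)$ is fixed by the map $\Psi=(\Psi_1,\Psi_2)$ given by
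\begin{align*}
\Psi_1&=-(I+K)^{-1}\cS\Big(\tilde Pf+R\varphi+A(f)f+\cI(ff^\top)\varphi+\eps(\cI G_2)\varphi+\eps G_1\Big),\\
\Psi_2&=\eps\,\cI G_2 .
\end{align*}
By \eqref{R}, \eqref{Ptilde} and \eqref{inv}, we have $\|\Psi(0)\|\le C(e^{-L/8}+\eps)$. For the same reasons, on the ball $\|f\|+\|N\|\le\eta\le1$, the Lipschitz constant of $\Psi$ is at most $C(\eta+e^{-L/8}+\eps)$.

Fix $\eta$ small, then $L$ large and $\eps_0$ small. For all $\rho\in\cD^\Z$ and $\eps\le\eps_0$, the map $\Psi$ sends this ball into itself and contracts it by a factor at most $1/2$. Its unique fixed point is the limit of the iterates $\Psi^n(0)$. It yields a solution $(\varphi(s),M(s))$ of \eqref{syss}, bounded by $C$ in $\cX\times\cA$. We define
\[
\xi(\rho)=(\varphi(0),M(0)).
\]

\medskip
\noindent{\sl Proof of Property (1).}
The bound follows from \eqref{schur}. Suppose that the $\rho_j$ are holomorphic in a parameter. For each $s$, the entries of $p(s)$ are then holomorphic in the parameter.

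The iterates $\Psi^n(0)$ are built from $p$ and $\rho$ by products, integrals over fixed real intervals and uniformly convergent series, including the Neumann series of $(I+K)^{-1}$. Their entries are therefore holomorphic for each $s$. They converge uniformly in the parameter, so the entries of $\xi(\rho)$ are holomorphic. Finally, a bounded map into $\cE$ with holomorphic entries is holomorphic.

\medskip
\noindent{\sl Proof of Property (2).}
If $\rho$ is real, then all the iterates are real and $t(s)$ is a bi-Lipschitz homeomorphism of $\R$. As a function of $t$, the pair $(\varphi,M)$ satisfies \eqref{sys} entry by entry, in integrated form.

By \eqref{schur}, this pair and the right side of \eqref{sys} are bounded in $\cE$. So the pair is Lipschitz in norm, the right side is continuous in norm, and we have a classical solution on $\R$. Decreasing $\eps_0$ if necessary, we get $\eps\|B\|\le1/4$.

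\medskip
\noindent{\sl Proof of Property (3).}
The map $\Psi$ for $\sigma\rho$ is obtained from the map for $\rho$ by the substitutions $k\mapsto k+1$ and $s\mapsto s+L$, which preserve the norms. By uniqueness, the two fixed points are related in the same way. The two time variables satisfy $t_\rho(s+L)=t_{\sigma\rho}(s)+L\rho_0$, and (3) follows.

\medskip
\noindent{\sl Proof of Property (4).}
At $s=0$ we have $|\varphi|\ge\varphi_0(0)=1$. At $s=L/2$, which corresponds to $t=L\rho_0/2$,
\[
|\varphi|^2\le C\sum_kw(L/2-s_k)^2\le CL^{-4}.
\]
This is at most $1/4$ provided that $L$ was chosen large enough. \hfill$\Box$

\end{document}
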